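\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, amsthm, hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition} \newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bR}{{\mathbb R}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bE}{{\mathbb E}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ent}{Ent}
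\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Global well-posedness via entropy bounds]{Almost sure global well-posedness of nonlinear wave equations on $\bR^3$ via entropy bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the defocusing wave equation on $\bR^3$ with power $3<p\le5$ and unit-scale randomized data. We assume that the unit-scale pieces of the data are bounded by the power law that corresponds to Sobolev regularity $s$. Unique global solutions are shown to exist almost surely for every $s>0$ if $p\le\frac12(17-\sqrt{73})\approx4.23$. For larger $p$ we obtain an explicit threshold, which is at most $\frac{p-4}{2(p-1)}$ and equals $\frac18$ for the quintic equation. The threshold in the literature is $\frac{p-3}{p-1}$. The proof replaces the free evolution by a martingale, generated by a description of the solution that has small entropy.
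\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the global solvability, for rough random data, of
\begin{equation}\label{nlw}
\left\{\begin{aligned}
-\partial_t^2u+\Delta u&=|u|^{p-1}u \text{ on }\bR\times\bR^3,\\
(u,\partial_tu)|_{t=0}&=(f_1,f_2),
\end{aligned}\right.
\end{equation}
with $3<p\le5$. L\"uhrmann and Mendelson \cite{LM2} proved almost sure global well-posedness for $p<5$ and unit-scale randomizations of data in $\cH^s=H^s(\bR^3)\times H^{s-1}(\bR^3)$ with $\frac{p-1}{p+1}<s<1$. We treat data whose frequency distribution is bounded by a power law. For such data we reach every positive regularity in a range of powers that extends beyond $p=4$, and every regularity above $\frac18$ for all $p\le5$.

\medskip

The regularity singled out by scaling is $s_c=\frac32-\frac2{p-1}>\frac12$, and below it \eqref{nlw} is ill-posed \cite{CCT}. The use of random data to pass such barriers goes back to Bourgain \cite{Bo} and to Burq and Tzvetkov \cite{BT1}. After randomization, local solutions to \eqref{nlw} exist for all $s\ge0$, so the difficulty is to continue them.

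Burq and Tzvetkov \cite{BT2} did this for $p=3$ on the torus, by a Gronwall estimate for the energy of the difference between the solution and the free evolution. Oh and Pocovnicu \cite{OP} added an integration by parts in time and handled $p=5$, $s>\frac12$. The result of \cite{LM2}, which improved on \cite{LM1}, builds on their idea. For $3<p<5$, Sun and Xia \cite{SX} reached $s>\frac{p-3}{p-1}$ on the torus, and Latocca \cite{La} included the endpoint, also on $\bR^3$. To our knowledge these are the best published thresholds, also for the data considered here.

\subsection{Randomization procedure}

We use the randomization of \cite{LM1,LM2}. Fix an even function $0\le\psi\in C_c^\infty(B(0,1))$ whose integer translates sum to $1$, and let $P_k=\psi(D-k)$ for $k\in\bZ^3$. Let $h_k,l_k$ be complex random variables on $(\Omega,\bP)$ with $h_{-k}=\overline{h_k}$ and $l_{-k}=\overline{l_k}$. Enumerate as $(\gamma_n)$ the variables $h_0,l_0$ and the real and imaginary parts of $h_k,l_k$, with one $k$ taken from each pair $\pm k\neq0$. We assume that the $\gamma_n$ are independent and that, for some $c>0$,
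\begin{equation}\label{subg}
\int e^{\lambda\gamma_n}\,d\bP\le e^{c\lambda^2}\quad\text{for all $n$ and all }\lambda\in\bR.
\end{equation}
Gaussian and Bernoulli variables are admissible. For real-valued $f=(f_1,f_2)$ we set
\[
f^\omega=\Bigl(\sum_kh_kP_kf_1,\ \sum_kl_kP_kf_2\Bigr),\qquad
u_f^\omega=\cos(t|\nabla|)f_1^\omega+\frac{\sin(t|\nabla|)}{|\nabla|}f_2^\omega.
\]

\subsection{Statement of the main result}

Let $p_*=\frac12(17-\sqrt{73})$. Put $s_*(p)=0$ for $3<p\le p_*$, and for $p_*\le p\le5$ put
\begin{equation}\label{sstar}
s_*(p)=\frac{2-(\kappa_p-1)(5-p)}{2(\kappa_p-2)(p-1)},\qquad
\kappa_p=\frac{7p-5+\sqrt{3(p-3)(11p-1)}}{2(p+1)}.
\end{equation}
This expression vanishes at $p_*$ and is positive on $(p_*,5]$. For $p_*\le p\le5$ one has $\kappa_p\ge p-1$, and hence $s_*(p)\le\frac{p-4}{2(p-1)}$.

\begin{theorem}\label{main}
Let $3<p\le5$ and $s>s_*(p)$. Suppose that $f$ is real-valued and
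\begin{equation}\label{hyp}
\sup_{k\in\bZ^3}\,\langle k\rangle^{s+\frac32}\|P_kf\|_{\cH^0}<\infty.
\end{equation}
Then, almost surely, \eqref{nlw} with data $f^\omega$ has a global solution $u=u_f^\omega+v$ with
\[
(v,\partial_tv)\in C(\bR;\cH^1),\qquad v\in L^{\frac{2p}{p-3}}_{t,loc}L^{2p}_x(\bR\times\bR^3),
\]
and it is the only solution of this form.
\end{theorem}

The thresholds compare as follows, rounded to three decimals.
\[
\begin{array}{l|ccccc}
p&3.5&4&4.2&4.5&5\\\hline
\text{\cite{LM2}}&0.556&0.600&0.615&0.636&\text{--}\\
\text{\cite{SX,La,OP}}&0.200&0.333&0.375&0.429&0.500\\
\text{Theorem \ref{main}}&0&0&0&0.051&0.125
\end{array}
\]

\begin{remark}
Condition \eqref{hyp} implies $f\in\cH^{s'}$ for all $s'<s$, and no more. The model case is $\hat f_1=\langle\xi\rangle^{-s-3/2}$, $\hat f_2=\langle\xi\rangle^{-s-1/2}$, which is not in $\cH^s$. For $p\le p_*$ the theorem therefore covers every power law for which the data lie in $\cH^0$.

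Still, \eqref{hyp} is an additional hypothesis, absent from \cite{LM2,OP,SX,La}. It prevents the norm from being carried by a sparse set of frequencies, and Lemma~\ref{info} depends on it. We do not prove the statement one would most like, namely global existence for all $f\in\cH^s$, $s>0$ and $p\le5$. Both the removal of \eqref{hyp} and the range $0<s\le s_*(p)$ are left open.
\end{remark}

We now describe the proof. The earlier arguments subtract $u_f^\omega$, and the loss of regularity comes from the term in the energy increment that is linear in $u_f^\omega$. We construct instead an increasing family of $\sigma$-algebras $\cX_N$. Roughly, $\cX_N$ determines the frequencies $\lesssim N$ of the whole trajectory up to a pointwise error $N^{-\sigma}$, with $\sigma$ slightly below $s$. We subtract smoothed martingale differences of $u$ along this family. The main part of the linear term then vanishes in expectation.

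The price is the energy of the conditional expectation of the high-frequency data given $\cX_N$. By \eqref{hyp}, it is at most about $N^{-1-2s}$ times the entropy of the information in $\cX_N$. Conversely, each unit of this entropy is spent on a fluctuation of energy at least $N^{-1-2\sigma}$, and an energy identity traces these fluctuations back to the initial time. Since $\sigma<s$, the two bounds close. The errors in the energy identity are worst where the solution concentrates. By finite speed of propagation there are few such places, and we cut them out.

\begin{remark}
Replacing the free evolution by one adapted to the solution is the idea behind the works of Bringmann \cite{Br} and of Deng, Nahmod and Yue \cite{DNY}. Reducing conditional fluctuations by revealing little information is the principle of the pinning lemma and of Eldan's decomposition theorem, see \cite{El,EM}. Lemma~\ref{info} is a Hilbert space version of a bound of Russo and Zou \cite{RZ}. The commutator in Lemma~\ref{comm} is of the type used by Constantin, E and Titi \cite{CET}. From \cite{OP} we take the integration by parts in time and the passage from truncated to full data by perturbation.
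\end{remark}

\subsection{Notation}

We write $F(u)=|u|^{p-1}u$, $\Box=\partial_t^2-\Delta$, $\partial=(\partial_t,\nabla)$ and $u[t]=(u(t),\partial_tu(t))$. The energy of $z$ at time $t$ is
\[
E(z(t))=\int_{\bR^3}\mathsf e(z)\,dx,\qquad \mathsf e(z)=\tfrac12|\partial z|^2+\tfrac1{p+1}|z|^{p+1}.
\]
We set $X(I)=L_t^{2p/(p-3)}L_x^{2p}(I\times\bR^3)$. The letters $J,K,M,N,\mu,\nu$ denote dyadic numbers.

Until the last subsection we fix integers $T,R\ge2$ and a real cutoff $\chi\in C_c^\infty(B(0,R))$. We let $\cD$ be the cube $[-R-2T-10,R+2T+10]^3$. Constants may depend on $p,s,f,c,T,\chi$ and on fixed exponents, but never on dyadic parameters. At frequency level $N$, the notation $A\lessapprox B$ means $A\le C(\log N)^CB$.

\medskip

\noindent{\it Organization of the paper:} Section~\ref{prelim} contains the analytic and probabilistic tools. In Section~\ref{proof} we record the local theory, prove the energy bounds and deduce Theorem~\ref{main}.

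\section{Preliminaries}\label{prelim}

\subsection{Deterministic preliminaries}

For $I=[t_0,t_1]\subset[0,T]$, let $\cI G$ solve $\Box\,\cI G=G$ with zero data at $t_0$. The Strichartz estimates \cite{KT} and H\"older's inequality give
\begin{equation}\label{str}
\begin{gathered}
\|z\|_{X(I)}+\|z[\cdot]\|_{L^\infty_t\cH^1}\lesssim\|z[t_0]\|_{\cH^1}+\|\Box z\|_{L^1_tL^2_x},\\
\|F(u)-F(\tilde u)\|_{L^1_tL^2_x}\lesssim(\|u\|_{X(I)}+\|\tilde u\|_{X(I)})^{p-1}\|u-\tilde u\|_{X(I)}.
\end{gathered}
\end{equation}

\begin{proposition}[Finite energy solutions; \cite{GV,SS,BG}]\label{det}
Let $3<p\le5$. For data in $\cH^1$, \eqref{nlw} has a unique solution with $u[\cdot]\in C([0,T];\cH^1)$ and $u\in X([0,T])$. It depends continuously on the data and conserves the energy $E$, and $\|u\|_{X([0,T])}\le C(E,T)$ with $C$ non-decreasing in $E$.
\end{proposition}

We need smoothing operators with compactly supported kernels, each of which factors through the next. Given an integer $m\ge2$, fix an even real $b\in C_c^\infty(B(0,\frac12))$ with $\hat b(\xi)=1+O(|\xi|^m)$, where $\hat b(0)=\int b$. Define $\hat\phi(\xi)=\prod_{j\ge0}\hat b(2^{-j}\xi)$. The partial products are bounded by $C\langle\xi\rangle^C|\hat b(\xi)|$. Hence $\phi$ is smooth, even and supported in the closed unit ball, and $\hat\phi=1+O(|\xi|^m)$. Let $b_\mu=\mu^3b(\mu\,\cdot)$, $\phi_\mu=\mu^3\phi(\mu\,\cdot)$ and $Q_\mu a=\phi_\mu*a$. Then
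\begin{equation}\label{fact}
Q_\nu a=b_\nu*Q_{2\nu}a,\qquad
|Q_{2\nu}a-Q_\nu a|(x)\lesssim\nu^{-1}\sup_{B(x,1/(2\nu))}|\nabla Q_{2\nu}a|.
\end{equation}

Given $0<\sigma<1$, let $\cY$ be the set of finite energy free waves $y$ on $[0,T]\times\bR^3$ that are supported in $[0,T]\times\cD$ and satisfy $\|y\|_{C^\sigma_{t,x}}\le1$. This norm includes the supremum norm. For $y\in\cY$ and $\nu\ge1$,
\begin{equation}\label{yder}
|\partial Q_\nu y|\le C_0\nu^{1-\sigma}.
\end{equation}
This is clear for spatial derivatives. For $\partial_t$, use Taylor's formula with step $1/\nu$ and $|\partial_t^2Q_\nu y|=|\Delta Q_\nu y|\lesssim\nu^{2-\sigma}$.

\begin{definition}
Let $\iota\in\{0,1\}$. At a given time, a function $g\ge1$ \emph{controls $a$ with index $\iota$} if, for all $\nu\ge1$ and $|x'-x|\le5/\nu$,
\[
|Q_\nu a(x')|\le g(x)^{\frac2{p+1}},\qquad|\partial Q_\nu a(x')|\le g(x)+\iota C_0\nu^{1-\sigma}.
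\]
The smallest such function is denoted by $g_\iota[a]$.
\end{definition}

If $g$ controls $a$, then summing \eqref{fact} gives, for almost every $x$,
\begin{equation}\label{osc}
|a(x)|\le g(x)^{\frac2{p+1}},\qquad
|a(x)-Q_\nu a(x')|\lesssim\frac{g(x)+\iota\nu^{1-\sigma}}\nu\quad\text{if }|x'-x|\le\frac5\nu.
\end{equation}
By \eqref{yder} and the Hardy--Littlewood maximal theorem,
\begin{equation}\label{max}
\|g_0[z]\|_{L^2(\cD)}^2+\|g_1[y+z]\|_{L^2(\cD)}^2\lesssim1+E(z)\qquad\text{for }y\in\cY.
\end{equation}
If $a$ is random and $g$ controls $a$, then $\bE[g|\cG]$ controls $\bE[a|\cG]$ by Jensen's inequality. Norms of controlling functions are always taken over $\cD$.

\subsection{Probabilistic preliminaries}

Write $\chi f^\omega=\sum_n\gamma_n\mathbf f_n$, and let $k_n$ be the frequency attached to $\gamma_n$. By \eqref{hyp}, for every $A$,
\begin{equation}\label{decay}
|\hat{\mathbf f}_{n,1}(\xi)|+\langle\xi\rangle^{-1}|\hat{\mathbf f}_{n,2}(\xi)|
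\lesssim_A\langle k_n\rangle^{-s-\frac32}\sum_\pm\langle\xi\pm k_n\rangle^{-A}.
\end{equation}
Let $y_J$ be the free wave with data $\sum_{J/2\le|k_n|<J}\gamma_n\mathbf f_n$. For $J=1$ the sum is over $k_n=0$.

\begin{lemma}\label{hold}
For $0<s'<s$, almost surely
\[
\cN:=\sup_{J\ge1}\ \max_{0\le j\le m+1}J^{s'-j}\|\partial^jy_J\|_{L^\infty([0,T]\times\bR^3)}<\infty.
\]
\end{lemma}

\begin{proof}
By \eqref{decay}, the derivatives of order $j$ of the free wave with data $\mathbf f_n$ are $O(\langle k_n\rangle^{j-s-3/2})$. Independence and \eqref{subg} then give $\|\partial^jy_J(t,x)\|_{L^r(\Omega)}\lesssim_{j,r}J^{j-s}$ for $r<\infty$. Since $y_J$ is supported in $[0,T]\times\cD$, Sobolev embedding on cubes of side $1/J$ bounds the mean of $\|\partial^jy_J\|_\infty$ by $CJ^{j-s+4/r}$ for $r>4$. Take $r$ large and sum in $J$.
\end{proof}

In the next two lemmas, $\bE$ and the conditional Shannon entropy $\Ent$ refer to $\bP'=\bP(\,\cdot\,|\Omega')$, where $\Omega'$ is an event with $\bP(\Omega')\ge\frac12$.

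\begin{lemma}\label{info}
Let $\cA=\sigma(\gamma_n:|k_n|<J)$ and $\Xi=\sum_{J\le|k_n|<K}\gamma_n\mathbf f_n$. For every random variable $Z$ with finitely many values,
\[
\bE\bigl\|\bE[\Xi\,|\,\cA,Z]\bigr\|_{\cH^1}^2\lesssim J^{-1-2s}\bigl(1+\Ent(Z|\cA)\bigr).
\]
\end{lemma}

\begin{proof}
By \eqref{decay} and Cauchy--Schwarz,
\[
\sum_{|k_n|\ge J}\langle\Phi,\mathbf f_n\rangle_{\cH^1}^2\lesssim J^{-1-2s}\|\Phi\|_{\cH^1}^2.
\]
Hence $\int e^{\langle\Phi,\Xi\rangle}d\bP\le e^{\Theta\|\Phi\|^2}$ with $\Theta=CJ^{-1-2s}$. Write $\bE[\Xi|\cA,Z]=\Phi_Z$ and $\bP'(Z=z|\cA)=\pi_z$, where $\Phi_z$ and $\pi_z$ are $\cA$-measurable and $\sum_z\pi_z\le1$ everywhere. Under $\bP$, the sum $\Xi$ is independent of $\cA$. Therefore
\[
\int\sum_z\pi_z\exp\Bigl(\frac{\langle\Phi_z,\Xi\rangle}{2\Theta}-\frac{\|\Phi_z\|^2}{4\Theta}\Bigr)d\bP\le1.
\]
Keep only the term $z=Z$, use $\bP'\le2\bP$ and apply Jensen's inequality. As $\bE\langle\Phi_Z,\Xi\rangle=\bE\|\Phi_Z\|^2$, this gives $\bE\|\Phi_Z\|^2\le4\Theta(\log2+\Ent(Z|\cA))$.
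\end{proof}

Let $\cG$ be a $\sigma$-algebra, $U$ a bounded real random variable and $h>0$. To \emph{measure $U$ with precision $h$} means to replace $\cG$ by $\cG'=\cG\vee\sigma(j)$, where $j$ is the integer nearest to $(U-\bE[U|\cG])/h$, with ties rounded down.

\begin{lemma}\label{round}
We have $|U-\bE[U|\cG'']|\le h$ for every $\cG''\supset\cG'$. For every $\lambda\ge2$,
\[
\Ent(j|\cG)\le4\lambda h^{-2}\,\bE\bigl|\bE[U|\cG']-\bE[U|\cG]\bigr|^2+3e^{-\lambda}.
\]
\end{lemma}

\begin{proof}
The variable $U$ lies within $h/2$ of $\bE[U|\cG]+hj$, which is $\cG'$-measurable. This gives the first claim, and also $|\bE[U|\cG']-\bE[U|\cG]|\ge h|j|/2$. The second claim follows from Gibbs' inequality $\Ent(j|\cG)\le\lambda\bE j^2+\log\sum_{n\in\bZ}e^{-\lambda n^2}$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}

\subsection{Local theory and the energy bounds}

Call a subset of $I\times\bR^3$ \emph{causal} if it contains the solid backward light cone of each of its points. On a causal set, $\cI G$ depends only on the values of $G$ in that set.

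\begin{lemma}\label{stab}
For $y\in X(I)$, the equation $u=y-\cI F(u)$ has at most one solution in $X(I)$. Suppose that it has a solution of norm at most $A$, and that $\|\tilde y-y\|_{X(I)}$ is sufficiently small in terms of $A$ and $T$. Then the equation with $\tilde y$ has a solution of norm at most $A+1$. The same holds on any causal set.
\end{lemma}

\begin{proof}
Split $I$ into $O_A(1)$ intervals on which the norm of $u$ is small. On each of them in turn, \eqref{str} shows that the equation for $\tilde u-u$ is a contraction. At each step, $\|F(\tilde u)-F(u)\|_{L^1_tL^2_x}$ is bounded by a constant times the sum of $\|\tilde y-y\|_{X(I)}$ and the same norm on the preceding intervals. This gives existence and the bound. Uniqueness follows from \eqref{str} on intervals where both solutions are small.
\end{proof}

\begin{lemma}\label{local}
There are $\eta,r_0>0$ with the following property. Let $u$ be a finite energy solution, $y\in\cY$ and $z=u-y$. Let $r\le r_0$ and $r^3\le e\le r^{-\frac{5-p}{p-1}}$. If $\int_{B(x_0,4r)}\mathsf e(z)(t_0)\le\eta e$, then
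\[
\int_{B(x_0,2r)}\mathsf e(z)(t)\lesssim e\qquad\text{for }t_0\le t\le\min(t_0+r,T).
\]
\end{lemma}

\begin{proof}
Rescale by $u\mapsto r^{2/(p-1)}u(t_0+rt,x_0+rx)$. This replaces $e$ by $\tilde e=er^{(5-p)/(p-1)}\le1$, and now $|y|\le r^{2/(p-1)}\le\tilde e^{1/(p+1)}$. Cut off $z[0]$ to $B(0,4)$ without changing it on $B(0,3)$. The result has $\cH^1$ norm $O((\eta\tilde e)^{1/(p+1)})$.

For small $\eta$ and $r_0$, \eqref{str} and a continuity argument give $\|u\|_X\lesssim\tilde e^{1/(p+1)}$ on the causal set $\{|x|\le3-t,\ 0\le t\le1\}$. There we get $\|F(u)\|_{L^1_tL^2_x}\lesssim\tilde e^{p/(p+1)}\le\tilde e^{1/2}$. The linear local energy inequality yields $\|\partial z(t)\|^2_{L^2(B(0,2))}\lesssim\tilde e$. Finally, \eqref{str} and Sobolev embedding yield $\|z(t)\|_{L^{p+1}(B(0,2))}\lesssim\tilde e^{1/(p+1)}$.
\end{proof}

We may assume that $s<\frac12$. Fix $s_*(p)<\sigma<s'<s$. Let $u=u^K$ be the solution with the smooth data $\sum_{J\le K}y_J[0]$. We measure its energy modulo H\"older continuous free waves:
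\[
\cK(t)=\inf_{y\in\cY}E\bigl((u-y)(t)\bigr).
\]
This function is continuous in $t$. The key estimate is the following.

\begin{proposition}\label{key}
There is $\eps>0$ such that, for every sufficiently large dyadic $N_0$, there is $L=L(N_0)$ with
\[
\bP\Bigl(\sup_{0\le t\le T}\cK(t)>L\Bigr)\le\bP(\cN>\log N_0)+CN_0^{-\eps/2}\qquad\text{for all }K.
\]
\end{proposition}

Its proof occupies Subsections \ref{s:par}--\ref{s:energy}.

\subsection{Parameters and concentration points}\label{s:par}

Set
\[
q=\max(p,p_*),\qquad\kappa=\kappa_q,\qquad\alpha=\frac{2(q-2)}{q+1},\qquad\beta=\frac{q-2}3.
\]
Then $\frac23<\beta\le\alpha\le1$, and
\begin{equation}\label{kappa}
\kappa+\frac4\kappa=3+2\alpha,\qquad3<\kappa\le3+\beta.
\end{equation}
The identity restates \eqref{sstar}. The bounds follow from the monotonicity of $x+4/x$ for $x\ge2$, because $2\alpha>\frac43$ and
\[
\beta+\frac4{3+\beta}-2\alpha=\frac{(1-\beta)(4-\beta-\beta^2)}{(1+\beta)(3+\beta)}\ge0.
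\]
In particular $\kappa\alpha\ge\kappa\beta>2$.

For a level $N\ge N_0$, let $M=M_N$ be the largest dyadic number not exceeding $N^\varkappa$, where $\varkappa=(\kappa-1+\sigma)/(\kappa-\frac{q+1}{q-1})>1$. Define
\begin{gather*}
\Lambda=M^{\frac{2(q-3)}{q-1}},\qquad H_\mu=N^{1-\sigma}\Bigl(\frac\mu N\Bigr)^\kappa,\qquad
e_\mu=\frac\mu\Lambda,\qquad G_\mu=(e_\mu\mu^3)^{\frac12},\\
\theta_\mu=H_\mu\mu^{-\frac32},\qquad\lambda_\mu=\Lambda H_\mu\mu^{-3},\qquad r_\mu=N^{-\sigma}+H_\mu^\alpha\mu^{-1}.
\end{gather*}
Their dependence on $N$ is suppressed. We shall determine $\partial Q_\mu u$ up to an error $H_\mu$ for $N\le\mu\le M$. The choice of $M$ gives $H_M\sim G_M=M^{\frac{q+1}{q-1}}$, and so $H_\mu\lesssim G_\mu$ for $\mu\le M$.

We have $\Lambda\sim N^{a_0}$ with $a_0=\varkappa\frac{2(q-3)}{q-1}$, and
\[
1+2\sigma-a_0=\frac{2(\kappa-2)(q-1)}{(\kappa-1)(q-1)-2}\,\bigl(\sigma-s_*(p)\bigr)>0.
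\]
This is the only place where the threshold enters. The exponent $a_0$ increases with $\sigma$, so $a_0\ge1+2s_*(p)\ge1$. Fix $0<\eps<\sigma$ so small that $(1-\eps)s'>\sigma$, that $(1-\eps)(1+2s)\ge1+2\sigma+\eps$, and that
\begin{equation}\label{gain}
\Lambda\theta_N^2=\lambda_NH_N\lesssim N^{-\eps}.
\end{equation}
Then fix $m\ge2/\eps$ in the definition of $Q_\mu$.

\begin{lemma}\label{num}
Let $\Gamma_\mu(h)=\min(h,G_\mu)^\alpha+(e_\mu h)^\beta$ and $H_{\mu,\nu}=\min(H_\nu,e_\mu^{1/2}\nu^{3/2})$. For $N\le\mu\le M$,
\[
\sum_{\nu\ge\mu}\nu^{-2}\Gamma_\mu(H_{\mu,\nu})\lesssim\lambda_\mu,\qquad
r_\mu\lesssim\min\Bigl(\mu\lambda_\mu,\frac{H_\mu}\mu\Bigr).
\]
In particular $r_\mu^2\lesssim\lambda_\mu H_\mu=\Lambda\theta_\mu^2$.
\end{lemma}

\begin{proof}
Put $x=\mu/M\le1$ and $y=\nu/M$. We have $H_M^\alpha\sim(e_MH_M)^\beta\sim M^2\lambda_M$ and $\lambda_\mu=\lambda_Mx^{\kappa-3}$. Thus the sum is bounded by $C\lambda_M$ times
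\[
\sum_yy^{-2}\min(y^\kappa,x^2)^\alpha+x^\beta\sum_yy^{-2}\min(y^\kappa,y^{3/2})^\beta
\lesssim x^{2\alpha-\frac4\kappa}+x^\beta\lesssim x^{\kappa-3},
\]
by \eqref{kappa}. The term $\nu=\mu$ gives $H_\mu^\alpha\lesssim\mu^2\lambda_\mu$. Since $\Lambda\gtrsim N$, we also have $N^{-\sigma}\lesssim N\lambda_N\le\mu\lambda_\mu$. The bound $r_\mu\lesssim H_\mu/\mu$ is immediate.
\end{proof}

Set $L=M_{N_0}^4$, so that $N_0^4\le L\le N_0^C$. From now on $\bE$ and $\Ent$ refer to $\bP$ conditioned on $\Omega'=\{\cN\le\log N_0\}$. For large $N_0$ we have $\bP(\Omega')\ge\frac12$. On $\Omega'$ the energy of $u$ has a deterministic bound depending on $K$ and $N_0$, which makes the expectations below finite.

Let $J_N$ be the largest dyadic number not exceeding $N^{1-\eps}$. On $\Omega'$,
\begin{equation}\label{tail}
y^{>N}:=\sum_{J_N<J\le K}y_J\in\cY,\qquad|y^{>N}|\le N^{-\sigma},\qquad|u(0)|\lesssim\log N_0.
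\end{equation}
Taking $N=N_0$ shows that $\cK(0)\le N_0^3<L$. Let $t_*$ be the first time at which $\cK=L$, and let $t_*=T$ if there is none. By \eqref{max},
\begin{equation}\label{apriori}
\|u(t)\|_{L^{p+1}}^{p+1}+\|g_1[u](t)\|_{L^2}^2\lesssim L\qquad\text{for }t\le t_*.
\end{equation}
Together with the equation, this bounds $Q_\mu u$ and its space-time derivatives of order at most two by $N^C$, for $1\le\mu\le M$ and $t\le t_*$.

For each dyadic rational $t\le t_*$ choose $y^t\in\cY$ with $E((u-y^t)(t))<2L$. To make the choice measurable, take the first such element of a fixed sequence that is dense in $\cY$ for the energy norm. For $N\le\mu\le M$, call $(t,x)\in\mu^{-1}\bZ^4$ a \emph{concentration point} of level $N$ if $0\le t\le t_*$ and
\[
\int_{B(x,4/\mu)}\mathsf e(u-y^t)(t)>\eta e_\mu.
\]
For each $\mu$ there are $O(\mu L/e_\mu)=O(L\Lambda)$ such points. Let $\cB_N$ consist of the concentration points of all levels from $N_0$ to $N$, together with all points of $M_{N_0}^{-1}\bZ^4\cap([0,T]\times\cD)$. Then
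\begin{equation}\label{count}
\#\cB_N\lessapprox L\Lambda.
\end{equation}
Let $d=d_N$ denote the space-time distance to $\cB_N$.

Suppose that $N\le\mu\le M$, $t\le t_*$ and $d(t,x)\ge2/\mu$. Then Lemma~\ref{local} applies with $r=1/\mu$ and $e=e_\mu$ at a neighboring point of $\mu^{-1}\bZ^4$. It gives $\int_{B(x,1/\mu)}\mathsf e(u-y)(t)\lesssim e_\mu$ for some $y\in\cY$. Since $\nu^{1-\sigma}\lesssim e_\mu^{1/2}\nu^{3/2}$ for $\nu\ge\mu$, we conclude from \eqref{yder} that
\begin{equation}\label{A}
|Q_\mu u|\lesssim G_\mu^{\frac2{p+1}},\qquad|\partial Q_\nu u|\lesssim e_\mu^{\frac12}\nu^{\frac32}\quad(\nu\ge\mu)\qquad\text{where }d\ge\frac2\mu.
\end{equation}
Finally let $g_{\cB}=\max_{N\le\nu\le M}H_\nu\mathbf 1_{\{d<5/\nu\}}$. Since $H_\nu^2\lesssim\nu^4/\Lambda$, \eqref{count} gives
\begin{equation}\label{gB}
\|g_{\cB}\|_{L^2_{t,x}}^2\lessapprox L.
\end{equation}

\subsection{A commutator estimate}

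Let $\cC_\mu(a)=Q_\mu F(a)-F(Q_\mu a)$. The following lemma is deterministic and concerns one fixed time.

\begin{lemma}\label{comm}
Let $N\le\mu\le M$. Suppose that $a$ and $a'$ are supported in $B(0,R+2T+2)$, obey the bounds \eqref{A}, and are controlled with index $\iota$ by a function $g\ge g_{\cB}$. Suppose also that $\delta=a-a'$ satisfies
\begin{equation}\label{close}
|Q_\nu\delta|\lesssim H_\nu/\nu\quad\text{where }d\ge5/\nu,\qquad\text{for }N\le\nu\le M.
\end{equation}
Then, where $d\ge5/\mu$,
\begin{equation}\label{low}
g^\alpha|Q_\mu\delta|\lesssim r_\mu g,\qquad g^\alpha|Q_\mu\delta|^2\lesssim\lambda_\mu g^2+r_\mu g.
\end{equation}
Where $d\ge10/\mu$, we have $|\cC_\mu(a)-\cC_\mu(a')|\le\Phi_1+\iota\Phi_2$ with
\[
\|\Phi_1\|_{L^1}\lesssim\lambda_\mu\|g\|_{L^2}^2,\qquad\|\Phi_2\|_{L^2}\lesssim r_\mu\|g\|_{L^2}.
\]
\end{lemma}

\begin{proof}
We first prove \eqref{low} at a given point. If $g\ge H_\mu$, put $\nu=\mu$. Otherwise let $\nu\ge N$ be minimal with $g<H_\nu$. Then $d\ge5/\nu$, because $g\ge g_{\cB}$. In both cases \eqref{close} and \eqref{fact} give $|Q_\mu\delta|\lesssim H_\nu/\nu$. For $\nu=N$ this bound is $N^{-\sigma}$, and \eqref{low} follows. For $\nu>N$ we have $g\gtrsim H_\nu$. As $\kappa\alpha>2$,
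\[
g^{\alpha-j}|Q_\mu\delta|^j\lesssim H_\nu^\alpha\nu^{-j}\le H_\mu^\alpha\mu^{-j},\qquad j=1,2,
\]
and \eqref{low} follows from Lemma~\ref{num}.

Now let $d(x)\ge10/\mu$ and $a_\vartheta=a'+\vartheta\delta$. Then
\begin{gather*}
(\cC_\mu(a)-\cC_\mu(a'))(x)=\int_0^1\!\!\int W(y)\delta(y)\,dy\,d\vartheta,\\
W(y)=\phi_\mu(x-y)\bigl[F'(a_\vartheta(y))-F'(Q_\mu a_\vartheta(x))\bigr].
\end{gather*}
The function $a_\vartheta$ obeys \eqref{A} and is controlled by $g$. We bound its size by Hedberg's argument \cite{He}. For $|y-x|\le2/\mu$, \eqref{fact} and \eqref{A} give
\[
|a_\vartheta-Q_\mu a_\vartheta|(y)\lesssim\sum_{\nu\ge\mu}\nu^{-1}\min\bigl(g(y)+\nu^{1-\sigma},\,e_\mu^{\frac12}\nu^{\frac32}\bigr)\lesssim1+(e_\mu g(y))^{\frac13}.
\]
Since $p\le q$, it follows that
\begin{equation}\label{size}
|a_\vartheta(y)|^{p-2}+|Q_\mu a_\vartheta(x)|^{p-2}\lesssim\min\bigl(\Gamma_\mu(g(y)),\,g(y)^\alpha\bigr).
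\end{equation}

Expand $\delta=Q_\mu\delta+\sum_{\nu\ge\mu}(Q_{2\nu}-Q_\nu)\delta$. By \eqref{osc}, \eqref{size} and \eqref{low},
\[
|W\,Q_\mu\delta|\lesssim\mu^3g^\alpha\Bigl(\frac g\mu+\iota\Bigr)|Q_\mu\delta|\lesssim\mu^3(\lambda_\mu g^2+\iota r_\mu g).
\]
As $W$ is supported in $|y-x|\le1/\mu$, this term is acceptable.

For the other terms, the evenness of $b$ and \eqref{fact} give
\[
\int W(Q_{2\nu}-Q_\nu)\delta=\frac12\iint b_\nu(y-y')\bigl(W(y)-W(y')\bigr)\bigl(Q_{2\nu}\delta(y)-Q_{2\nu}\delta(y')\bigr)dy\,dy'.
\]
Only $y,y'\in B(x,2/\mu)$ contribute. With $\bar g=g(y)+g(y')$ we have
\begin{align*}
|W(y)-W(y')|&\lesssim\mu^3\nu^{-1}\min(\Gamma_\mu(\bar g),\bar g)\,(\bar g+\iota\nu^{1-\sigma}),\\
|Q_{2\nu}\delta(y)-Q_{2\nu}\delta(y')|&\lesssim\nu^{-1}\min(\bar g+\iota\nu^{1-\sigma},H_{\mu,\nu}).
\end{align*}
The first bound follows from \eqref{osc}, \eqref{size} and $|\nabla\phi_\mu|\lesssim\mu^4$. The second follows from the control by $g$, \eqref{A} and \eqref{close}. The last of these is not needed for $\nu\ge M$, where $H_{\mu,\nu}\sim e_\mu^{1/2}\nu^{3/2}$.

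Note that $\Gamma_\mu(h)$ is increasing and $\Gamma_\mu(h)/h$ is non-increasing. Distinguishing whether or not $\bar g\ge\iota\nu^{1-\sigma}$, we see that the product of the two bounds is
\[
\lesssim\mu^3\bigl(\nu^{-2}\Gamma_\mu(H_{\mu,\nu})\,\bar g^2+\iota\nu^{-2\sigma}\bar g\bigr).
\]
Integrate in $y,y'$ and apply Young's inequality in $x$. Lemma~\ref{num} sums the result over $\nu$.
\end{proof}

\subsection{Construction of the filtration}

We define inductively
\[
\cF_{N_0}\subset\cX_{N_0}\subset\cF_{2N_0}\subset\cX_{2N_0}\subset\cdots,
\]
starting from the trivial $\sigma$-algebra $\cX_{N_0/2}$. Let $\tau=N^{-A}$ with $A$ a large fixed integer, and let $t_N=\tau\lfloor t_*/\tau\rfloor$. Thus $t_N\le t_{2N}\le t_*$. Put $M'=M_{N/2}\sim M$ and $\cA_N=\sigma(\gamma_n:|k_n|<J_N)$.

Let $\cF_N$ be generated by $\cX_{N/2}$, $\cA_N$ and the following data:
\begin{itemize}
\item the time $t_N$ and the set $\cB_N$;
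\item the integer parts of $Q_Mu$ at the points of $M^{-1}\bZ^4$ with $0\le t\le t_N$ and $d\le30/M'$.
\end{itemize}
By \eqref{count}, the logarithm of the number of possible values of these data is $\lessapprox L\Lambda$.

Choose smooth functions $0\le\rho_\mu\le1$ on $\bR^4$, determined by $\cB_N$, with
\[
\rho_\mu=0\ \text{ if }d\le10/\mu,\qquad\rho_\mu=1\ \text{ if }d\ge20/\mu,\qquad|\partial^j\rho_\mu|\lesssim\mu^j.
\]
Define
\[
\bar u=\bE[u|\cF_N],\qquad\delta=u-\bar u,\qquad\varphi_\mu=\rho_\mu Q_\mu\delta\quad(N\le\mu\le M).
\]
Let $Y_N$ be the free wave with data $Q_N\varphi_N[t_N]$ at time $t_N$.

Starting from $\cG_{-1}=\cF_N$, go through the times $i\tau\in[0,T]$ in increasing order. At time $i\tau$ make the following measurements, one after another in a fixed order.
\begin{enumerate}
\item If $i\tau\le t_N$, measure $\mu(b_{\mu/2}*\varphi_\mu)(i\tau,x)$ and the components of $(b_{\mu/2}*\partial\varphi_\mu)(i\tau,x)$ with precision $H_\mu/\log N$, for all $N\le\mu\le M$ and $x\in\tau\bZ^3\cap\cD$.
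\item If $i\tau=t_N$, also measure $NY_N$ and the components of $\partial Y_N$ with precision $H_N/\log N$, at all points of $\tau\bZ^4\cap([0,T]\times\cD)$.
\end{enumerate}
Formally, each variable is multiplied by the indicator of the stated event, which belongs to $\cF_N$. Let $\cG_i$ be the $\sigma$-algebra obtained after time $i\tau$, and let $\cX_N$ be the last one. There are at most $N^C$ measurements.

\begin{lemma}\label{B}
For $N\le\mu\le M$ and $t\le t_N$,
\[
\mu|Q_\mu\delta|+|\partial Q_\mu\delta|\lesssim H_\mu\qquad\text{where }d\ge5/\mu.
\]
Hence $\mu|\varphi_\mu|+|\partial\varphi_\mu|\lesssim H_\mu$ on $[0,t_N]\times\bR^3$.
\end{lemma}

\begin{proof}
For $N=N_0$ the region does not meet $[0,T]\times\cD$, and there is nothing to prove. Let $N>N_0$. Since $t_N$ and $d$ are $\cF_N$-measurable, \eqref{A} and the polynomial bounds after \eqref{apriori} also hold for $\bar u$ when $t\le t_N$.

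Where $d_{N/2}\ge21/(2\nu)$, the measurements (1) of level $N/2$ with $\mu=2\nu$ are measurements of $2\nu Q_\nu u$ and $\partial Q_\nu u$, up to $\cF_{N/2}$-measurable terms. We apply Lemma~\ref{round} and use the polynomial bounds to pass from grid points to all points with $t\le t_N$. As $d_{N/2}\ge d$, this gives
\begin{equation}\label{prev}
\nu|Q_\nu\delta|+|\partial Q_\nu\delta|\lesssim H_\nu\quad\text{where }d\ge11/\nu,\qquad\text{for }N\le\nu\le M'/2.
\end{equation}
If $8\mu\le M'$, the claim follows from $Q_\mu\delta=b_\mu*b_{2\mu}*Q_{4\mu}\delta$.

The remaining $\mu$ are comparable to $M$, so by \eqref{fact} it suffices to treat $\mu=M$. By \eqref{A}, $|\partial Q_M\delta|\lesssim G_M\sim H_M$ where $d\ge2/M$. If $d\ge25/M'$, this bound shows that $Q_M\delta$ differs from its local average $Q_{M'/2}\delta$ by $O(H_M/M)$, and \eqref{prev} applies. If $5/M\le d<25/M'$, then within distance $2/M$ there is a point at which the integer part of $Q_Mu$ is recorded in $\cF_N$. There $|Q_M\delta|\le1\lesssim H_M/M$, and the gradient bound finishes the proof.
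\end{proof}

Next we show that $\varphi_\mu$ nearly solves a linear equation whose potential is already known to $\cF_N$.

\begin{lemma}\label{lin}
For $N\le\mu\le M$ there is an $\cF_N$-measurable function $\zeta$, Lipschitz in time, with $|\zeta-Q_\mu\bar u|\lesssim1$, such that $V=F'(\zeta)\ge0$ satisfies
\[
(\Box+V)\varphi_\mu=\Psi-\bE[\Psi|\cF_N]\qquad\text{on }[0,t_N]\times\bR^3.
\]
Here $\Psi=\Psi_1+\Psi_2$ with both terms supported in $\supp\rho_\mu$. With norms taken over $[0,t_N]\times\bR^3$,
\[
\bE\|\Psi_1\|_{L^1}+\mu^{-1}\bE\|\varphi_\mu\partial_tV\|_{L^1}\lessapprox\lambda_\mu L,\qquad
\bE\|\Psi_2\|_{L^2}^2\lessapprox r_\mu^2L.
\]
\end{lemma}

\begin{proof}
The function $g=g_1[u]+\bE[g_1[u]|\cF_N]+g_{\cB}$ controls $u$ and $\bar u$ with index $1$. By \eqref{apriori} and \eqref{gB}, $\|g\|_{L^2_{t,x}}^2\lessapprox L$. The pieces $\bar u_\nu=(Q_{2\nu}-Q_\nu)\bar u$ satisfy $\nu|\bar u_\nu|+|\partial_t\bar u_\nu|\le C_1(g+\nu^{1-\sigma})$. Set
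\[
\zeta=Q_1\bar u+\sum_{1\le\nu<\mu}\operatorname{sgn}(\bar u_\nu)\bigl(|\bar u_\nu|-2C_1\nu^{-\sigma}\bigr)_+.
\]
Then $|\zeta-Q_\mu\bar u|\lesssim1$. The term with index $\nu$ vanishes unless $g\ge\nu^{1-\sigma}$. Hence $|\partial_t\zeta|\lessapprox g$ and $|\partial_tV|\lessapprox g^{1+\alpha}$ almost everywhere.

By Lemma~\ref{B}, Lemma~\ref{comm} applies to $u$ and $\bar u$. In particular \eqref{low} gives $|\varphi_\mu\partial_tV|\lessapprox r_\mu g^2\lesssim\mu\lambda_\mu g^2$. Define
\[
\Psi=[\Box,\rho_\mu]Q_\mu\delta-\rho_\mu\bigl(Q_\mu F(u)-Q_\mu F(\bar u)-VQ_\mu\delta\bigr).
\]
The difference $(\Box+V)\varphi_\mu-\Psi$ is $\cF_N$-measurable, and $\bE[\varphi_\mu|\cF_N]=0$. This proves the equation.

The first term of $\Psi$ is $O(\mu H_\mu)$ and is supported in $\{d\le20/\mu\}$. Its $L^1$ norm is $\lesssim\mu^{-3}H_\mu\#\cB_N\lessapprox\lambda_\mu L$. The bracket in the second term equals
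\[
\cC_\mu(u)-\cC_\mu(\bar u)+O\bigl(g^\alpha(1+|Q_\mu\delta|)|Q_\mu\delta|\bigr),
\]
and Lemma~\ref{comm} provides the required splitting.
\end{proof}

\subsection{The entropy bound}

Write $\bE_N=\bE[\,\cdot\,|\cX_N]$ and $\Xi_N=y^{>N}[0]$.

\begin{lemma}\label{ent}
For all $N\ge N_0$, we have $\bE\|\bE_N\Xi_N\|_{\cH^1}^2\lessapprox N^{-\eps}L$.
\end{lemma}

\begin{proof}
We have $\cX_N=\cA_N\vee\sigma(Z_N)$, where $Z_N$ lists the discrete data and the measured integers of all levels up to $N$. It takes finitely many values. Put $D_N=\Ent(Z_N|\cA_N)$ and $S_N=\bE\|\bE_N\Xi_N\|_{\cH^1}^2$. By Lemma~\ref{info} and the choice of $\eps$,
\begin{equation}\label{SN}
S_N\lesssim N^{-\eps}\theta_N^2(1+D_N).
\end{equation}

\emph{Step 1: Entropy is bounded by energy.} Set
\[
\varphi_\mu^i=\bE[\varphi_\mu|\cG_i]-\bE[\varphi_\mu|\cG_{i-1}],\qquad
I_\mu=\sum_i\bE\|\partial\varphi_\mu^i(i\tau)\|_{L^2}^2.
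\]
Each quantity measured at time $i\tau$ is a linear functional of $\varphi_\mu[i\tau]$, with $\mu=N$ in case (2). It is bounded by $C\mu^{3/2}\|\partial\varphi_\mu(i\tau)\|_{L^2}$. This follows from H\"older's and Sobolev's inequalities and, in case (2), conservation of the linear energy.

Apply Lemma~\ref{round} with $\lambda$ a large multiple of $\log N$. The chain rule for entropy and the orthogonality of martingale differences give
\begin{equation}\label{DN}
D_N-D_{N/2}\lessapprox L\Lambda+\sum_{N\le\mu\le M}\theta_\mu^{-2}I_\mu,
\end{equation}
where $D_{N_0/2}=0$.

\emph{Step 2: The energy comes from time zero.} We claim that
\begin{equation}\label{Imu}
I_\mu\lessapprox S_N+\theta_\mu^2L\Lambda.
\end{equation}
Take $V$ and $\Psi$ from Lemma~\ref{lin}, extended by $0$ to $t>t_N$. For $i\ge-1$ let $\Pi_i=\bE_N-\bE[\,\cdot\,|\cG_i]$. This is an orthogonal projection that commutes with multiplication by $\cF_N$-measurable functions. Put
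\[
z_i=\Pi_i\varphi_\mu,\qquad\cE_i(t)=\bE\int|\partial z_i|^2+Vz_i^2\,dx.
\]
We have $z_{i-1}=z_i+\varphi_\mu^i$. The two summands are orthogonal, also with the weight $V\ge0$. Therefore
\begin{equation}\label{jump}
\cE_i(i\tau)+\bE\|\partial\varphi_\mu^i(i\tau)\|_{L^2}^2\le\cE_{i-1}(i\tau).
\end{equation}

On the event $t_N\le i\tau$ there are no later measurements, so $z_i=0$. On its complement, $[i\tau,(i+1)\tau]\subset[0,t_N]$. On this interval $(\Box+V)z_i=\Pi_i\Psi$, and $\mu|z_i|+|\partial z_i|\lesssim H_\mu$ by Lemma~\ref{B}. Hence
\begin{align*}
\cE_i'&=\bE\int2\,\partial_tz_i\,\Psi+z_i\,\varphi_\mu\,\partial_tV\,dx\\
&\le\cE_i+\bE\|\Psi_2\|_{L^2_x}^2+CH_\mu\,\bE\Bigl[\mathbf 1_{t<t_N}\bigl(\|\Psi_1\|_{L^1_x}+\mu^{-1}\|\varphi_\mu\partial_tV\|_{L^1_x}\bigr)\Bigr].
\end{align*}
Multiply by $e^{-t}$, integrate, and sum over $i$ using \eqref{jump}. By Lemmas \ref{lin} and \ref{num},
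\[
I_\mu\lessapprox\cE_{-1}(0)+\theta_\mu^2L\Lambda.
\]

Now $z_{-1}=\rho_\mu Q_\mu\Pi_{-1}u$, and $\Pi_{-1}u[0]=\Pi_{-1}\Xi_N$ has mean square $\cH^1$ norm at most $S_N$. By \eqref{tail}, $V(0)\lessapprox1$. By Lemma~\ref{B}, the term in which the derivative falls on $\rho_\mu$ contributes $O(H_\mu^2\mu^{-3}\#\cB_N)$. Thus $\cE_{-1}(0)\lessapprox S_N+\theta_\mu^2L\Lambda$, which proves \eqref{Imu}.

\emph{Step 3: Absorption.} Since $\theta_\mu\ge\theta_N$, the bounds \eqref{SN}, \eqref{DN} and \eqref{Imu} give
\[
D_N-D_{N/2}\lessapprox L\Lambda+N^{-\eps}D_N.
\]
For large $N_0$ we deduce $D_N\le\frac32D_{N/2}+C(\log N)^CL\Lambda$. As $\Lambda\sim N^{a_0}$ with $a_0\ge1$, iteration yields $D_N\lessapprox L\Lambda$. The lemma now follows from \eqref{SN} and \eqref{gain}.
\end{proof}

\subsection{Proof of the energy bounds}\label{s:energy}

\begin{proof}[Proof of Proposition \ref{key}]
Let $\Delta_N=\bE_{2N}-\bE_N$. Let $\varphi_N,V,\zeta,\Psi$ be the objects of level $N$ with $\mu=N$. Define
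\[
\eta_N=\Delta_N\varphi_N=\rho_NQ_N\Delta_Nu,\qquad
w_N=\begin{cases}Q_N\eta_N,&t\le t_N,\\ \Delta_NY_N,&t\ge t_N.\end{cases}
\]
The two expressions for $w_N$ have the same Cauchy data at $t_N$. If $J_N\ge K$, then $u$ is $\cA_N$-measurable and $w_N=0$. In this proof we set
\[
w=\sum_{N\ge N_0}w_N,\qquad v=u-w.
\]

The measurements (2), Lemma~\ref{round} and the bound $|\partial Y_N|+|\partial^2Y_N|\le N^C$ give
\[
N|\Delta_NY_N|+|\partial\Delta_NY_N|\lesssim N^{1-\sigma}/\log N\qquad\text{on }[0,T]\times\bR^3.
\]
Hence $\sum_N\Delta_NY_N\in\cY$ for large $N_0$. This free wave has the same data as $w$ at $t_*$, so
\begin{equation}\label{Kv}
\cK(t_*)\le E(v(t_*)).
\end{equation}
With Lemma~\ref{B} we also obtain
\begin{equation}\label{w}
N|w_N|+|\partial w_N|\lesssim N^{1-\sigma},\qquad|w|\lesssim N_0^{-\sigma},\qquad\|w\|_{C^\sigma_{t,x}}\lesssim1.
\end{equation}
By \eqref{apriori}, $\|v(t)\|_{L^{p+1}}^{p+1}\lesssim L$ for $t\le t_*$. We shall bound the finite quantity
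\[
E_*=\sup_{0\le t\le T}\bE\,E(v(t\wedge t_*)).
\]

\emph{Step 1: The initial energy.} At $t=0$, the Cauchy data of $v$ are those of the orthogonal sum
\[
\bE_{N_0}u+\sum_N\Bigl[(1-Q_N^2)\Delta_Nu+Q_N\bigl((1-\rho_N)Q_N\Delta_Nu\bigr)\Bigr].
\]
By Lemma~\ref{ent} and the definition of $\Omega'$, the data of $\bE_{N_0}u$ have mean square $\cH^1$ norm $O(N_0^3+N_0^{-\eps/2}L)$. Next,
\[
\Delta_Nu[0]=\Delta_N\Xi_N=(\Xi_N-\Xi_{2N})+\bE_{2N}\Xi_{2N}-\bE_N\Xi_N.
\]
The vanishing moments of $\phi$ give
\[
\|(1-Q_N^2)(\Xi_N-\Xi_{2N})\|_{\cH^1}\lessapprox N^{-m}J_{2N}^{m+1}\lesssim N^{-1}.
\]
Lemma~\ref{ent} bounds the other two terms.

By \eqref{tail} and \eqref{yder}, $N|Q_N\Delta_Nu|+|\partial Q_N\Delta_Nu|\lesssim H_N$ at $t=0$. So the term containing $1-\rho_N$ has linear energy $\lesssim H_N^2N^{-3}\#\cB_N\lessapprox N^{-\eps}L$. Finally, $|v(0)|\lesssim\log N_0$. Altogether,
\begin{equation}\label{E0}
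\bE\,E(v(0))\lesssim N_0^{-\eps/2}L.
\end{equation}

\emph{Step 2: The increment.} Let $\mathcal R=F(u)-F(v)-F'(v)w$. Then
\begin{equation}\label{dE}
\frac d{dt}E(v)=-\int\mathcal R\,\partial_tv\,dx-\sum_N\int\bigl(w_N\,\partial_tF(v)+\partial_tv\,\Box w_N\bigr)dx.
\end{equation}
We integrate over $[0,t\wedge t_*]$ and take expectations. We have $|\mathcal R|\lesssim(1+|v|)^{p-2}w^2$ and $2(p-2)\le p+1$. So the first term contributes $O(N_0^{-2\sigma}(L+E_*))$.

Fix $N$. On $[t_N,t_*]$, which has length at most $\tau$, we have $\Box w_N=0$. Integrating by parts in time and using \eqref{w} and $\|F(v)\|_{L^1_x}\lesssim L$, we bound the contribution of this interval by $CN^{-\sigma}L$.

On $[0,t_N]$, Lemma~\ref{lin} gives $\Box\eta_N=\Delta_N\Psi-V\eta_N$. The $N$-th integral in \eqref{dE} therefore equals
\begin{equation}\label{three}
\int\bigl(F'(Q_Nv)-V\bigr)\eta_N\,Q_N\partial_tv+\int\Delta_N\Psi\;Q_N\partial_tv+\int\eta_N\,\partial_t\cC_N(v).
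\end{equation}
The event $\{t\le t_N\}$ belongs to $\cF_N$. On it, $w_{N'}$ is $\cX_N$-measurable for $N'<N$, and $w_{N'}=\Delta_{N'}w_{N'}$ for $N'\ge N$. Hence, on this event,
\begin{equation}\label{mart}
\Delta_Nv=\Delta_N\delta-Q_N\eta_N,\qquad v-\bE_Nv=\delta-\bE_N\delta-\sum_{N'\ge N}w_{N'}.
\end{equation}

\emph{First term of \eqref{three}.} On $\supp\rho_N$ we have $|Q_Nv-\zeta|\lesssim1$, by Lemmas \ref{B} and \ref{lin} and by \eqref{w}. The integrand is thus $O(N^{-\sigma}(1+|Q_Nv|)^{p-2}|Q_N\partial_tv|)$. It contributes $O(N^{-\sigma}(L+E_*))$.

\emph{Second term.} Under the expectation we move $\Delta_N$ onto $Q_N\partial_tv$. By \eqref{mart} and Lemma~\ref{B}, $|\Delta_NQ_N\partial_tv|\lesssim H_N$ on $\supp\rho_N$. We use this bound against $\Psi_1$, and Cauchy--Schwarz against $\Psi_2$. By Lemma~\ref{lin} and \eqref{gain}, the contribution is
\[
\lessapprox H_N\lambda_NL+r_N(LE_*)^{1/2}\lesssim N^{-\eps}(L+E_*).
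\]

\emph{Third term.} We integrate by parts in time. The boundary terms are $O(N^{-\sigma}L)$. Since $\bE_N\partial_t\eta_N=0$, we may subtract the $\cX_N$-measurable function $\cC_N(\bE_Nv)$ in the remaining integral. Its expectation is then bounded by
\[
CH_N\,\bE\int_0^{t_N}\!\!\int_{\{d\ge10/N\}}|\cC_N(v)-\cC_N(\bE_Nv)|\,dx\,dt.
\]
We apply Lemma~\ref{comm} to $v$ and $\bE_Nv$, with $\mu=N$, index $\iota=0$ and
\[
g=g_0[v]+\bE_Ng_0[v]+g_{\cB}.
\]
The proof of that lemma uses \eqref{A} only for spatial derivatives, and these bounds pass from $u$ to $v$ by \eqref{w}. Condition \eqref{close} follows from \eqref{mart}, \eqref{w} and Lemma~\ref{B}. By \eqref{max} and \eqref{gB}, the contribution is $\lessapprox H_N\lambda_N(L+E_*)\lesssim N^{-\eps}(L+E_*)$.

\smallskip

Summing over $N$ and using \eqref{E0}, we find $E_*\lesssim N_0^{-\eps/2}(L+E_*)$. For large $N_0$ this gives $E_*\lesssim N_0^{-\eps/2}L$. If $\sup\cK>L$, then $\cK(t_*)=L$. By \eqref{Kv} and Markov's inequality, this event has probability $O(N_0^{-\eps/2})$ conditionally on $\Omega'$.
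\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{main}]
We first remove the frequency truncation. Suppose that $\sup_{[0,T]}\cK\le L$. Given $t_0$, choose $y\in\cY$ with $E((u^K-y)(t_0))\le2L$. By Proposition~\ref{det}, the solution with data $(u^K-y)[t_0]$ has $X$ norm at most $C(L)$. Its linear part differs from that of $u^K$ by $y$, and $\|y\|_{X(I)}\lesssim|I|^{(p-3)/(2p)}$. Lemma~\ref{stab} therefore bounds $u^K$ on an interval starting at $t_0$ whose length depends only on $L$. Hence $\|u^K\|_{X([0,T])}\le C'(L)$.

By Lemma~\ref{hold}, $\sum_{J>K}y_J\to0$ in $X([0,T])$ almost surely. We apply Lemma~\ref{stab} again and let $K\to\infty$ in Proposition~\ref{key}. This shows that the data $\chi f^\omega$ have a solution in $X([0,T])$ outside an event of probability at most $\bP(\cN>\log N_0)+CN_0^{-\eps/2}$. Letting $N_0\to\infty$, we see that they have one almost surely.

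It remains to remove the cutoff. Almost surely the preceding conclusion holds for all integers $T\ge2$ and for a sequence of cutoffs that equal $1$ on balls exhausting $\bR^3$. Since $f\in\cH^0$, we also have $u_f^\omega\in X([0,T])$ almost surely, by the large deviation estimates in \cite[Section 2.2]{LM2}.

Fix such an $\omega$ and $T$. If $R_1$ is large, then $u_f^\omega$ has small $X$ norm on the causal set $\{|x|>R_1+t\}$. Lemma~\ref{stab}, applied to the zero solution, gives a solution there. A cutoff equal to $1$ on $B(0,R_1+2T+1)$ gives a solution on the causal set $\{|x|<R_1+2T+1-t\}$. These two sets cover $[0,T]\times\bR^3$, and the solutions agree on their intersection by uniqueness.

We obtain $u\in X([0,T])$ with $u=u_f^\omega-\cI F(u)$. By \eqref{str}, $v=-\cI F(u)$ has the stated regularity, and it is unique by Lemma~\ref{stab}. Since $T$ is arbitrary and the equation is reversible in time, the theorem follows.
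\end{proof}

\end{document}
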